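# Finite-time blow-up for second grade fluids and the Euler-α equations in H³(ℝ³)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct solutions of the unforced three-dimensional second grade fluid equations that start in $H^3(\mathbb R^3)$ and blow up in finite time. The viscosity is arbitrary and may be zero, which covers the Euler-α equations. The energy and the lifespan can be arbitrarily small.

## 1. Introduction

The second grade fluid equations [1] are
$$\partial_t(u-\alpha\Delta u)-\nu\Delta u+\operatorname{curl}(u-\alpha\Delta u)\times u+\nabla\pi=0,\qquad \operatorname{div}u=0, \tag{1}$$
with $\alpha>0$ and $\nu\ge0$. For $\nu=0$ they are the Euler-α equations of Holm, Marsden and Ratiu. Put $q=\operatorname{curl}(u-\alpha\Delta u)$.

**Known results.** The standard class for (1) is $H^3$. Cioranescu and Ouazar [2] proved local existence and uniqueness in this class, and global existence in two dimensions. In three dimensions with $\nu>0$, small solutions are global [3, 4]. On $\mathbb R^3$, Coulaud [5] showed that small solutions are asymptotically Newtonian; see also [6]. Global existence for large data is known for classes of axisymmetric flows without swirl [7, 8].

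For general data it has been open whether singularities can form, even when $\nu=0$; see [8, 9]. Blow-up is known for the Euler equations [10, 11], and has recently been obtained from smooth data [12, 13]. Those constructions do not apply to (1), where $\nabla u$ is two derivatives smoother than the transported field $q$.

**Theorem.** *Let $\alpha>0$, $\nu\ge0$ and $\varepsilon>0$. There are $T^*\in(0,\varepsilon)$ and a solution $u\in C([0,T^*);H^3(\mathbb R^3))$ of (1) such that $\|u(0)\|_{H^1}<\varepsilon$ and*
$$\int_0^{T^*}\|\nabla u(t)\|_{L^\infty}\,dt=\infty .$$
*The field $q(0)$ is compactly supported and lies in $L^p$ for some $p>2$.*

Since $H^3$ solutions are unique [2, 5], this datum has no global $H^3$ solution. Its vorticity $(1-\alpha\Delta)^{-1}q(0)$ lies in every weighted space $\mathbb H^2(m)$ of [5]. The smallness hypothesis there therefore cannot be removed, nor replaced by smallness of the energy. The theorem does not decide whether $C^\infty$ data can blow up.

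**Idea of the proof.** At small scales, $\nabla u$ is comparable to the flux of $q$, and flux through material loops is conserved when $\nu=0$. Storing a flux $\lambda$ in a thin solenoid of length $L$ costs about $\lambda^2/L$ in $\|q\|_2^2$. To store unbounded flux at finite cost in a bounded set, the solenoids must be folded many times.

Our solution alternates two phases on shrinking scales.

- In a *pause*, a vortex ring folds the fluid.
- In a *pulse*, a strong linear strain flattens that ring and inflates the next one. The strain is the sum of weak contributions from many larger scales.

Backward in time the two phases form a horseshoe, which multiplies the length of all stored flux by a fixed factor in each period. We prescribe each piece of $q$ at the time it is needed, transport it in both time directions, and obtain an exact solution by a fixed point argument.

Building a strain from many scales is an idea from [10, 11, 14]. Stretching and folding flux comes from dynamo theory [15]. Making vorticity ineffective by straining it is the Orr mechanism.

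## 2. Preliminaries

By scaling, take $\alpha=1$. Then
$$u=\mathcal Kq:=\operatorname{curl}\Big(\frac{1-e^{-|x|}}{4\pi|x|}*q\Big),\qquad \partial_tq+[u,q]=\nu\big((1-\Delta)^{-1}q-q\big),$$
where $[u,q]=u\cdot\nabla q-q\cdot\nabla u$. Multiply $u$ and $q$ by $e^{\nu t}$, take $t_*+\int_0^te^{-\nu s}ds$ as the new time, and move with a fluid particle. Writing $u^\circ=u-u(0)$, we get the equivalent system
$$\partial_tq+[w,q]=\tilde\nu(t)(1-\Delta)^{-1}q,\qquad w=(\mathcal Kq)^\circ . \tag{2}$$
Here $0\le\tilde\nu\le2\nu$ for $t-t_*$ small, and $\int\|\nabla u\|_\infty dt$ is unchanged.

Let $\mathcal K_0q=-\frac1{8\pi}\int\frac{x-y}{|x-y|}\times q(y)\,dy$. Expanding the kernel of $\mathcal K$ gives
$$\|\nabla(\mathcal K-\mathcal K_0)q\|_{W^{1,\infty}}\le C\|q\|_{L^1}. \tag{3}$$
The operator $\mathcal Sv=\mathcal K_0\operatorname{curl}v$ is convolution with the Stokeslet. Working *in units $(\ell,\lambda)$* means replacing $w,v,q$ by $(\lambda\ell)^{-1}w(\ell\,\cdot)$, $\lambda^{-1}\ell\,v(\ell\,\cdot)$, $\lambda^{-1}\ell^2q(\ell\,\cdot)$. This respects $\mathcal K_0$ and $\mathcal S$. If only a length unit is named, $\lambda=1$.

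We call $q$ *frozen* in a flow if it is transported as a vector field. We call a potential $v$ frozen if it is transported as a one-form; then $\operatorname{curl}v$ is frozen.

Write $x=(x_h,z)$ and $M=\operatorname{diag}(\frac12,\frac12,-1)$, and let $\mathcal R$ be the rotation by $\pi/2$ about the $z$-axis. From Section 5 on, all velocities are divergence free, vanish at $0$, and are symmetric under $z\mapsto-z$. Potentials are defined for $z>0$ and extended by this reflection. In particular $q_h$ is odd in $z$.

**Lemma 1.** *Let $0<\gamma<1$ and $R\ge1$. Suppose $v$ is supported in $|x|\le R$ and $\int_{B_r}|v|\le N\min(r^{2+\gamma},r^{2-\gamma})$ for all balls $B_r$. Then*
$$\|\nabla\mathcal Sv\|_{C^\gamma}\le C_\gamma N,\qquad |\nabla\mathcal Sv(x)|\le C_\gamma N\min(1,R^2/|x|^2).$$

*Proof.* The kernel of $\nabla\mathcal S$ is smooth off the origin and homogeneous of degree $-2$. Sum over dyadic shells. ∎

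We also use the seminorm
$$\|u\|_{(\gamma)}=|\nabla u(0)|+\sup_{x\neq0}e^{\gamma|\log|x||}\,\big|\nabla u(x)-1_{|x|<1}\nabla u(0)\big| .$$

## 3. A flow that folds

Fix $d=200$. For compact intervals and a map $g$, write $J'\to J$ if $g$ maps $J'$ diffeomorphically onto a neighbourhood of $J$.

**Lemma 2.** *There are $z_*>0$, $b\in(\frac34,1)$, $\Gamma\ge d$, $\psi_0\in C_c^\infty(\mathbb R^2)$ and a symmetric velocity $U(\vartheta,x)$, $0\le\vartheta\le1$, with flow $\bar\Phi_\vartheta$, having the following properties. Let $g(z)$ be the height of $\bar\Phi_1^{-1}(0,0,bz)$.*

*(a) $U=(\mathcal K_0\bar q)^\circ$, where $\bar q$ is frozen in $U$ and $\bar q(0)=\nabla\psi_0(x_h)\times\nabla1_{|z|>z_*}$. The gradient $\nabla U$ is log-Lipschitz and $O(\langle x\rangle^{-1})$. The support of $\bar q(1)$ misses the $z$-axis.*

*(b) There are an interval $I\subset(0,\infty)$ and disjoint intervals $I_1,\dots,I_d\subset\operatorname{int}I$ with $I_j\to I$ and $\frac34\Gamma\le g'\le\frac54\Gamma$ on $I_j$. Also $g(z_*)=z_*\in\operatorname{int}I_1$. For $z\in I_j$, the horizontal block of $D\bar\Phi_1$ at $\bar\Phi_1^{-1}(0,0,bz)$ is $\operatorname{diag}(\rho g'(z)/b,\,1/\rho)$ with $\frac12\le\rho=\rho(z)\le2$.*

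*(c) There are intervals $\dots\to J_2\to J_1\to J_0=I$ in $(0,\infty)$ with $\min J_m\to\infty$, and $\max J_m\le2\min J_m$ for large $m$.*

*Proof.* **A single ring.** Use cylindrical coordinates $(r,z)$ about a vertical axis. Under $\mathcal K_0$, a circle of unit circulation at $(r',z')$ has Stokes stream function
$$\frac{(rr')^{3/2}}{8\pi}f\Big(\frac{(r-r')^2+(z-z')^2}{rr'}\Big),\qquad f(y)=\int_0^{2\pi}\frac{\sin^2\phi\,d\phi}{\sqrt{y+4\sin^2(\phi/2)}} .$$
We have $f(0)=8/3$ and $f'<0$. As $y\to0$, $f'(y)=\frac12\log y+O(1)$ and $f''(y)=O(1/y)$. So the velocity kernel is log-Lipschitz in both points, and the ring at $(1,0)$ rises with speed $1/2\pi$.

Let $\mathcal B$ be the steady velocity in the frame of this ring. It is analytic off the ring, and $\mathcal B^r>0$ for $r,z>0$. At a small distance $\varrho$ from the ring,
$$\mathcal B=\tfrac1{4\pi}\log(1/\varrho)\,(z,1-r)+O(\varrho).$$
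Thus its stream function decreases along rays from $(1,0)$. Nearby orbits are closed curves around the ring, with periods tending to $0$.

We can therefore choose a closed orbit in $\varrho<\frac14$ at which the period has nonzero derivative. Choose a point $(R_1,\xi_0)$ on it with $R_1\ne1$ and $\xi_0>0$. Let $\mathsf T(\xi)$ be the period of the orbit through $(R_1,\xi)$, so that $\mathsf T'(\xi_0)\ne0$. Put $\Theta=m\mathsf T(\xi_0)$ with $m$ a large integer. Let $\tilde g(\xi)$ be the height of $\exp(\Theta\mathcal B)(R_1,\xi)$. This function is analytic on $\mathbb R$.

As $m\to\infty$,
$$\tilde g(\xi_0+y/m)\to\mathsf Z(-\mathsf T'(\xi_0)y)\quad\text{in }C^1_{\rm loc},$$
where $\mathsf Z$ is the height along the chosen orbit. The function $\mathsf Z$ is periodic, changes sign, and has simple zeros. Hence $\tilde g$ has $d$ zeros within $O(1/m)$ of $\xi_0$ at which the slopes are asymptotic to a common value $\Gamma=\text{const}\cdot m>0$. Let $\xi_1$ be one of them and set $g_\infty(y)=\tilde g(\xi_1+y)$. Then $g_\infty$ fixes $0$ and has branches as in (b) over a small interval $I\ni0$ that is independent of $m$.

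**Orbits from infinity.** There is $Z^\sharp$ such that $\mathcal B^z\le-1/4\pi$ for $|z|\ge Z^\sharp$. Consider the orbits starting at $(R_1,\xi)$ with $Z^\sharp+2<\xi<Z^\sharp+3$. They never return to their starting height, and conservation of the stream function keeps $r$ bounded on them. By Poincaré recurrence they cannot all remain in $z>-Z^\sharp$. So one of them, starting at $\xi^\sharp$, tends to $z=-\infty$.

For large $m$ it follows that $\tilde g(\xi^\sharp)<-1$, and that $\tilde g(\xi)\le\xi-2$ for $\xi\ge\xi^\sharp$. Also $\tilde g(+\infty)=+\infty$. Every point of $I$ therefore has a sequence of successive $g_\infty$-preimages tending to $+\infty$.

The points whose orbits stay in $\bigcup I_j$ form an uncountable set, while the iterates of $g_\infty$ have only countably many critical values. Choose a point of this set that is not such a value. Pull $I$ back along a long stretch of its itinerary, and then along its preimages. This gives a finite chain $J_k\to\dots\to J_0=I$, with $J_k$ as high as we wish and shorter than $1$.

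**Two annuli.** Let $\psi_0$ be radial and monotone, equal to $-\Theta$ for $r<1-\varepsilon$ and to $0$ for $r>1+\varepsilon$. The measure $\bar q(0)$ is then a superposition of circles. The frozen-in law says that each circle moves with the fluid and keeps its circulation. This is an ODE with a log-Lipschitz kernel, so Osgood's argument gives existence and continuous dependence. As $\varepsilon\to0$ and $z_*\to\infty$, the upper annulus converges, for $0\le\vartheta\le1$, to a ring descending with speed $\Theta/2\pi$. Away from the ring, the backward time-one map in the ring's frame converges to $\exp(\Theta\mathcal B)$ in $C^1_{\rm loc}$.

For fixed $\varepsilon$, the flow and its inverse are Hölder continuous. The circulation through a disc of radius $\varrho$ is thus $O(\varrho^c)$, and the velocity gradient is bounded and continuous. It follows that $|\bar q|(B_\varrho)=O(\varrho^2)$, which makes the gradient log-Lipschitz.

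Place the origin at a particle of the plane $z=0$ that ends at distance $R_1$ from the axis of the rings. Let that axis lie in $\{x_2=0\}$. This gives (a). Choose $b$ with $bz_*=z_*-\Theta/2\pi+\xi_1+o(1)$ so that $g(z_*)=z_*$. Then $g(z_*+y)-z_*\to g_\infty(y)$ in $C^1_{\rm loc}$, so the branches and the finite chain persist.

On $\{x_2=0\}$ the matrix $D\bar\Phi_1^{-1}$ splits into an entry $\rho$ in the $x_2$ direction, equal to a ratio of radii, and an $(x_1,z)$ block of determinant $1/\rho$. Inverting it gives the formula in (b).

Finally, the velocity of the annuli and its gradient decay away from them, uniformly in $\varepsilon$ and $z_*$. So $g'>0$ and $z/2\le g(z)\le z-1$ once $z-z_*$ exceeds a fixed constant. Take $J_k$ in this range, so that $g(\max J_k)<\min J_k$. Slightly enlarged successive preimages keep this property, which gives (c). ∎

## 4. Producing a prescribed strain

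Fix $0<c_0<C_0$. Call a pair $(\mathsf C,m)$ *admissible* if:

- $\mathsf C(t)$ is a measurable $2\times2$ matrix with $|\mathsf C|\le C_0$ and $\xi\cdot\mathsf C\xi\ge c_0|\xi|^2$;
- $m(t)$ is a real function with $|m|,|m'|\le C_0$.

Define $P(s,t)$ by $\partial_sP=\mathsf C(s)P$ and $P(t,t)=\mathrm{Id}$. Put
$$u[\psi,P]=\mathcal S\big(-\psi(Px_h)\nabla1_{|z|>1}\big).$$

**Lemma 3.** *For every $\epsilon>0$ there are $\psi_1,\psi_2\in C_c^\infty(\mathbb R^2)$, constant near $0$, and $K_0,\gamma_0>0$ with the following property. For all sufficiently large $L$, all admissible pairs and all $t$, the field*
$$u_L=\sum_{l=1}^2\int_{t-L}^{t+L}m(s)\,\mathsf C_{ll}(s)\,u[\psi_l,P(s,t)]\,ds$$
*satisfies $|\nabla u_L(0)-m(t)M|\le\epsilon/2$ and $\|u_L\|_{(\gamma_0)}\le K_0$.*

*Proof.* Write $P=P(s,t)$. Then $\|P\|\le e^{-c_0|s-t|}$ for $s<t$, $\|P^{-1}\|\le e^{-c_0|s-t|}$ for $s>t$, and both norms are at most $e^{C_0|s-t|}$.

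The Stokes flow of the force $\cos(\theta\cdot x_h)\delta(z)e_z$ is
$$u_h=\frac{\theta}{4|\theta|}\,z\,e^{-|\theta||z|}\sin(\theta\cdot x_h),\qquad u_z=\frac{1+|\theta||z|}{4|\theta|}e^{-|\theta||z|}\cos(\theta\cdot x_h). \tag{4}$$
Let $\psi(x_h)=\int\cos(\xi\cdot x_h)\,d\mathsf m(\xi)$. Then $\nabla u[\psi,P](0)$ is traceless and block diagonal, with horizontal block
$$\tfrac12\int\mathcal N(P^T\xi)\,d\mathsf m(\xi),\qquad \mathcal N(\theta)=\frac{\theta\otimes\theta}{|\theta|}e^{-|\theta|}.$$

**Choice of $\psi_l$.** The Fourier transform of $\mathsf k(y)=\exp(y-e^y)$ is Euler's Gamma function at $1-i\omega$, which never vanishes. Take a real $\phi$ with $\hat\phi\in C_c^\infty$ and $\int\phi=1$. Then $\phi_\varepsilon=\varepsilon^{-1}\phi(\cdot/\varepsilon)$ equals $\mathsf k*f$ for a Schwartz function $f$. Let $\mathsf m_l$ be the image of $f(y)dy$ under $y\mapsto e^{-y}e_l$. With $\theta=P^Te_l$,
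$$\int\mathcal N(P^T\xi)\,d\mathsf m_l=\frac{\theta\otimes\theta}{|\theta|^2}\,\phi_\varepsilon(\log|\theta|).$$
We have $|\log|\theta||\ge c_0|s-t|$. Near $s=t$ we have $\theta=e_l+O(|s-t|)$ and $\log|\theta|=\int_t^s\mathsf C_{ll}+O(|s-t|^2)$. So the integral of the last display against $m(s)\mathsf C_{ll}(s)\,ds$ tends to $m(t)\,e_l\otimes e_l$ as $\varepsilon\to0$, uniformly over admissible pairs. Fix a small $\varepsilon$.

The map $\xi\mapsto\mathcal N(P^T\xi)\in L^1(ds)$ has norm $O(1+|\log|\xi||)$ and is locally Lipschitz off $0$, again uniformly. With an arbitrarily small error we may therefore truncate and mollify $\mathsf m_l$, obtaining an even Schwartz function $\psi$. Next replace $\psi$ by $\psi\chi_0(\cdot/R)-(\psi-\psi(0))\chi_0(R\,\cdot)$, where $\chi_0$ is a radial cutoff. As $R\to\infty$, this changes $\hat\psi$ by $o(1)$ in $L^1((1+|\log|\xi||)d\xi)$. This defines $\psi_l$ and proves the first estimate.

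**The uniform bound.** Consider one of the two sheets, and measure $z$ from it. Put $\varsigma=|Px_h|+\|P\||z|$. By (4), each entry of the gradient is a combination of
$$e^{-|\theta||z|}\sin(\theta\cdot x_h)\quad\text{and}\quad|\theta||z|e^{-|\theta||z|\pm i\theta\cdot x_h},\qquad\theta=P^T\xi,$$
with bounded coefficients independent of $|\xi|$. After integration against $\hat\psi$, it is $O(\varsigma)$.

Now write $\xi=\varrho\omega$ with $|\omega|=1$, and integrate by parts in $\varrho$. The radial integral is $O\big((1+|P^T\omega||z|+|\omega\cdot Px_h|)^{-1}\big)$, and its integral over $\omega$ is $O(\varsigma^{-1/2})$. Since $\partial_s\log\varsigma\ge c_0$, the integral $\int\min(\varsigma,\varsigma^{-1/2})\,ds$ is bounded. So $\nabla u_L$ is uniformly bounded.

For $|x|\le\frac12$, (4) gives $|\nabla^2u[\psi,P]|\le C\min(\|P\|,\|P^{-1}\|)$, which is integrable in $s$. The gradient of (4) is $O(|\theta|)$-Lipschitz and the two sheets have opposite signs, so $|\nabla u[\psi,P]|\le C\|P\|$ everywhere. For $|x|\ge2$ we therefore have
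$$|\nabla u[\psi,P]|\le C\min\big(\|P\|,(\|P^{-1}\|/|x|)^{1/2}\big)\le Ce^{-c|s-t|}|x|^{-\gamma_0}$$
for small $\gamma_0$. ∎

## 5. A class of velocities

### 5.1 Parameters

Fix $\beta\in(0,\frac12]$ with $(1+\operatorname{Lip}\bar\Phi_1^{-1})^\beta\le d$, and a small absolute constant $\epsilon_0$. The other parameters are chosen in the order
$$k_0,\ R_0;\quad h_0;\quad k_1;\quad\tau;\quad H;\quad\delta,\ \mathsf p;\quad\epsilon;\quad\psi_l,\ K,\ \gamma;\quad B;\quad\kappa;\quad\ell_0;\quad C_*;\quad t_*.$$
Each may depend on all earlier ones. The numbers $h_0,\delta,\epsilon,\gamma,\kappa,\ell_0$ are small. Constants are marked as follows.

| Constant | May depend on |
|---|---|
| $\bar C$ | Lemma 2 only |
| $C,c$ | parameters before $\tau$ |
| $C',c'$ | parameters before $\epsilon$ |
| $C''$ | parameters before $\kappa$ |
| $C_\kappa$ | parameters up to and including $\kappa$ |

From now on $o(1)$ refers to $\kappa\to0$. Put $Z=\min J_{k_0}$.

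### 5.2 The target strain

Let $T=1/\kappa$. On $[0,T)$ define the clock $\sigma(t)=-\kappa^{-1}\log(1-\kappa t)$, with rate $\lambda=\sigma'=e^{\kappa\sigma}$. Define $t_n$ by $\sigma(t_n)=n$, and put $\lambda_n=e^{\kappa n}$ and $\mu_n=\kappa\lambda_n$. Then $T-t_n=1/\mu_n$. The *age* of an index $i$ is $\kappa(\sigma-i)$.

In the $n$-th period $[t_n,t_{n+1})$, put $\vartheta=\sigma-n$. The *pause* is $\vartheta\le1-\delta$, and the *pulse* is the rest of the period. Let $\mathsf p$ be smooth, positive and 1-periodic, with mean $1$ and with $\mathsf p\le\delta$ on $[0,1-\delta]$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set
$$S_i=\tau\big[\chi\,\lambda\,\mathsf p(\sigma)+(1-\chi)\lambda_i\big],\quad \chi=\chi(\kappa(\sigma-i)),\qquad \bar m_i=S_{i+1}-S_i .$$
For $t\ge T$ put $S_i=\tau\lambda_i$. At ages at most $1$, $S_i=\tau\lambda\mathsf p$ and $\bar m_i=0$. For $\sigma\ge i-1$,
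$$c'\lambda_i\le S_i\le C'\lambda_i,\qquad|\bar m_i|+\lambda_i^{-1}|\bar m_i'|\le C'\mu_i,\qquad\int_0^t\bar m_i\ge-C'\kappa. \tag{5}$$
For the last inequality, note that $\bar m_i$ would be nonnegative if $\mathsf p$ were replaced by $1$. The part containing $\mathsf p-1$ integrates to $O(\kappa)$ by parts. In the same way, $\int_{t_n}^{t_{n+1}}S_i\le\tau+C'\kappa$.

### 5.3 The unknowns

Put $\varpi(h)=h\log(e/h)$. Let $h(\vartheta)$ solve $h'=\bar C_0\varpi(h)$ with $h(0)=h_0$, where $\bar C_0$ is fixed in Section 8.2. Then $h(1)\to0$ as $h_0\to0$. Let $\eta=h'$ in the pause and $\eta=H$ in the pulse, and require $\int_0^1\eta\le1$. Put
$$D_i(t)=3e^{B\mu_i(t-t_i)}\le3e^B .$$
Choose $t_*<T$ with $C_*(T-t_*)\le\kappa$.

Let $\mathcal X$ be the convex set of families of velocities, measurable in time,
$$V_n(\vartheta,x)\ \ (n\ge0),\qquad W_i(t,x)\ \ (i\ge0,\ t_i\le t<T),\qquad Y(t,x)\ \ (t_*\le t<T),$$
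that satisfy the following bounds, where $m_i=\nabla W_i(t,0)$:
$$|\nabla V_n-\nabla U|\le\eta(\vartheta)\langle x\rangle^{-\beta/4}, \tag{V}$$
$$|m_i-\bar m_iM|\le\epsilon\mu_i,\qquad|\nabla W_i-1_{|x|<1}m_i|\le K\mu_i\,e^{-\gamma(|\log|x||-D_i(t))_+}, \tag{W}$$
$$|\nabla Y|\le C_*. \tag{Y}$$
We also require each gradient to be bounded in $L^\infty_tC^{\beta/2}_x$ by a large constant, which may depend on the component. These Hölder bounds provide $C^1$ flows and compactness. Their values enter no estimate, so they can be fixed last.

For large $K$ the set $\mathcal X$ is nonempty. Take $V_n=U$, $Y=0$, and $W_i$ equal to $\bar m_i$ times a divergence-free cutoff of $Mx$.

Given an element of $\mathcal X$, define on the $n$-th period
$$w=S_0Mx+\sum_{i\le n}z_iW_i(t,x/z_i)+\lambda\ell_n\mathcal R^nV_n(\vartheta,\mathcal R^{-n}x/\ell_n)+1_{t\ge t_*}Y, \tag{6}$$
where
$$A_i=S_0M+\sum_{j<i}m_j,\qquad z_i'=A_i^{zz}z_i,\qquad z_i(t_i)=Z\ell_i,\qquad\ell_{n+1}=b_ne^{-\tau}\ell_n .$$
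The number $b_n$ is defined in Section 6.1 from the flow during the $n$-th period. It is as close to $b$ as we wish. The definition of $w$ and the estimates below thus proceed by induction on $n$. We write $\Phi_{s\to t}$ for the flow of $w$.

### 5.4 Near-linearity

By symmetry, $A_i$ is block diagonal, with a horizontal block $A_i^h$ and an entry $A_i^{zz}$. By (W), $|A_i-S_iM|\le\epsilon\lambda_i$.

Put $a=\frac13\log(1/b)$. At time $t_{i+1}$ we have $\log(z_i/z_{i+1})=\log(1/b_i)+O(\epsilon)$. Afterwards its derivative is $\bar m_i+O(\epsilon\mu_i)$. So (5) gives
$$z_i\ge e^az_{i+1}. \tag{7}$$

In the $n$-th period define
$$\mathsf e(t,\rho)=\bar C\lambda(1+\eta)\langle\rho/\ell_n\rangle^{-\beta/4}+2C_*1_{t\ge t_*}.$$
This bounds the contribution of the last two terms of (6). The *label* of $x$ is the number $j$ of indices $i\le n$ with $z_i>|x|$. Then
$$|\nabla w-S_jM|+|w-S_jMx|/|x|\le3\epsilon\lambda_j+\mathsf e(t,|x|). \tag{8}$$
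Moreover, if $|\log(|x|/z_i)|\le y$ with $D_i\le y\le C''$, then
$$|\nabla w-A_i|+|w-A_ix|/|x|\le C_1\mu_iy+\mathsf e(t,|x|), \tag{9}$$
where $C_1$ is **independent of $B$ and $\kappa$**.

To prove (9), sum (W) over all indices $i'$, using (7). For $|i'-i|\le\kappa^{-1/2}$ we have $\mu_{i'}\le2\mu_i$ and $D_{i'}\le2D_i$. Among these indices, $O(y/a)$ contribute $O(\mu_i)$ each, and the others form a geometric series. All remaining indices contribute $o(\mu_i)$. The bound for $w$ follows in the same way after integrating (W) along rays. The same summation around the label $j$ gives an error $C''\mu_j\le\epsilon\lambda_j$ relative to $A_j$, which proves (8).

## 6. The flux attached to a velocity

### 6.1 The horseshoe

At time $t_n$ we describe the point $\ell_n\mathcal R^nx$ by its coordinate $x$. Define $\tilde\Phi_n$ by
$$\Phi_{t_n\to t_{n+1}}(\ell_n\mathcal R^nx)=\ell_n\mathcal R^ne^{\tau M}\tilde\Phi_n(x).$$
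On $|x|\le C'\ell_n$ all labels have age below $1$. During the pause, the rescaled velocity gradient there differs from $\nabla U$ by at most $h(1)+O(\tau\delta+\epsilon+\kappa)$ after integration in time. During the pulse it differs from $\tau\mathsf pM$ by $O((1+H)\delta+\epsilon+\kappa)$ after integration.

By the order of the parameters, $\tilde\Phi_n$ is as close to $\bar\Phi_1$ as we wish, in $C^1$ on any ball fixed before $h_0$. The backward map from time $t_{n+1}$ to time $t_n$ is
$$G_n(x)=\tilde\Phi_n^{-1}\big(b_n\mathcal R(e^{-3\tau/2}x_h,z)\big).$$
For $-k_1\le n<0$ we use the same formula with $\tilde\Phi_n=\bar\Phi_1$. We take $k_1\ge k_0$.

Let $Q=\{|x_h|\le R_0,\ z>0\}$, with $R_0\ge e^3Z$ large. Consider the part of $Q$ over one of the intervals $I_1,\dots,I_d,J_1,\dots,J_{k_0}$. If $b_n$ is near $b$, then $G_n$ maps this part into the interior of $Q$. Its height is $C^1$-close to $g(z)$, and its horizontal derivatives are $O(e^{-3\tau/2})$.

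We now define $b_n$. Start with $\Sigma_{-k_1}=Q\cap\{z=z_*\}$. Suppose $\Sigma_n$ is a graph over $|x_h|\le R_0$, through $(0,z_*)$, of slope at most $e^{-\tau}$. Since $g(z_*)=z_*$ and $g'(z_*)\ne0$, there is a unique $b_n$ near $b$ with $G_n(0,z_*)\in\Sigma_n$. The part of $G_n^{-1}\Sigma_n$ in $Q$ over $I_1$ is again such a graph; call it $\Sigma_{n+1}$. Along this branch, $G_n^{-1}$ multiplies vertical distances to the graphs by at most $2/\Gamma$.

A *step on $J$* is a function $\zeta\in C^1(Q)$ that equals $0$ below $J$, equals $1$ above $J$, and satisfies $|\nabla_h\zeta|\le e^{-\tau}\partial_z\zeta$.

Let $J'\to J$ be one of our arrows and let $\zeta$ be a step on $J$. Restrict $\zeta\circ G_n$ to heights in $J'$, using $1-\zeta\circ G_n$ instead if $g'<0$, and extend it by constants. By the chain rule this is a step on $J'$. We call it the pull-back of $\zeta$ along $J'$.

Fix a smooth step $\zeta_{-k_1}(z)$ on $I$, and define three families of steps:

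- $\zeta_{n+1}$ is the average of the pull-backs of $\zeta_n$ along $I_1,\dots,I_d$.
- $\zeta_n^F$ is obtained from $\zeta_{n-k_1}$ by $k_1$ successive pull-backs along $I_1$.
- $\zeta_n^E$ is obtained from $\zeta_{n-k_0}$ by successive pull-backs along $J_1,\dots,J_{k_0}$.

For large $k_1$ and $\tau$, $\nabla\zeta_n^F$ is supported in $|z-z_*|\le h_0$.

Two points closer than the gaps between the $I_j$ see only one term of the average. By the choice of $\beta$, this gives $[\zeta_{n+1}]_{C^\beta}\le\max([\zeta_n]_{C^\beta},\bar C)$. Hence every step $\zeta$ of index $n$ that occurs above satisfies
$$[\zeta]_{C^\beta}\le C,\qquad\int_{B_r\cap Q}|\nabla\zeta|\le Cr^2\min(1,r^\beta),\qquad|\nabla\zeta|\le C(2\Gamma/d)^n. \tag{10}$$
The second bound follows from the first by integrating on vertical lines.

### 6.2 Steps that leave the horseshoe

For $n\ge i$, Section 5.2 and the definition of $\ell_n$ give
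$$z_i(t_n)e^{-D_i(t_n)}\ge e^{-3}Ze^{a(n-i)}\ell_n .$$
At ages below $1$, $z_i$ changes by at most a factor $2$ during a pause. At any age it changes by at most $e^{2\tau}$ during a period. So $\mathsf e_i(t):=\mathsf e(t,z_ie^{-D_i})$ satisfies
$$\int_{t_i}^T\mathsf e_i\le\bar CZ^{-\beta/4}+\bar Ce^{\tau}(1+H)\delta+o(1)\le\epsilon_0. \tag{11}$$
The part of this integral with age at least $\frac14$ is $o(1)$.

Define the convex region
$$\mathcal D_i(t)=\Big\{z>0,\quad|x_h|\le z\exp\Big(-10\int_{t_i}^t\mathsf e_i\Big),\quad|\log(z/z_i)|\le D_i\Big\},$$
and fix $B=4C_1$.

**Lemma 4.** *The step $\zeta_i^E$, placed at time $t_i$, extends to a transported $C^1$ function on $\mathcal D_i(t)$ for $t_i\le t\le T$. In the length unit $z_i(t)$:*

1. *It is $0$ for $\log z\le1-D_i$ and $1$ for $\log z\ge D_i-1$.*
2. *We have $|\nabla_h\zeta_i^E|\le\partial_z\zeta_i^E$. At ages at least $\frac12$, $|\nabla_h\zeta_i^E|\le o(1)\,\partial_z\zeta_i^E$.*
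3. *We have $[\zeta_i^E]_{C^\beta}\le C''$, and hence $\int_{B_r\cap\mathcal D_i}|\nabla\zeta_i^E|\le C''r^{2+\beta}$.*

*Proof.* In $\mathcal D_i$ the left side of (9) is at most $E=2C_1\mu_iD_i+\mathsf e_i$. On the lateral boundary, trajectories satisfy
$$\tfrac d{dt}\log(|x_h|/z)\ge c'\lambda_i-5E>-10\,\mathsf e_i .$$
So backward trajectories can leave $\mathcal D_i$ only through the top or the bottom. Assign the value $1$ or $0$ in these two cases. Otherwise use the value at time $t_i$.

Inside $\mathcal D_i$ we have $|\frac d{dt}\log(z/z_i)|\le2E=D_i'+2\mathsf e_i$. So $|\log(z/z_i)|-D_i$ increases by at most $2\epsilon_0$ along a trajectory. At time $t_i$ it is at most $-2$ over $J_{k_0}$. The transition layer therefore never approaches the top or the bottom. This shows that the extension is $C^1$ and proves (1).

The gradient is transported as a covector. While its slope $\varkappa=|\nabla_h\zeta|/\partial_z\zeta$ is at most $1$, it obeys $\varkappa'\le-c'\lambda_i\varkappa+4E$. With (11) this proves (2).

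The difference $\xi$ of two trajectories in $\mathcal D_i$ satisfies $|\xi|'\ge(A_i^{zz}-E)|\xi|$, and $\int E\le C''$. Backward in time, $|\xi|/z_i$ thus grows by at most a factor $C''$. If one of two sufficiently close backward trajectories exits, then both carry the same value, by (1). Otherwise (10) applies at time $t_i$. This proves (3). ∎

### 6.3 The potentials

The *folding potential* $v_n^F$ is the frozen one-form that equals $\psi_0(x_h)\nabla\zeta_n^F$ at time $t_n$, in units $(\ell_n,\lambda_n)$ and rotated coordinates.

Extend $A_i$ to $t\ge T$ by $S_iM$. Put $\mathsf C_i=A_i^h-A_i^{zz}\mathrm{Id}$, with propagator $P_i$ as in Section 4. Under $\dot x=A_ix$, the matrix $P_i(s,t)$ takes the slope $x_h/z$ at time $t$ to the slope at time $s$.

In the time variable $\lambda_it$, the pair $(\mathsf C_i/\lambda_i,\ \bar m_i/\mu_i)$ is admissible for $t\ge t_i$, with $c_0,C_0$ independent of $\epsilon$. Let $\psi_1,\psi_2$ be given by Lemma 3, and take $K\ge2K_0+1$.

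Fix a large $L_0$, depending on the $\psi_l$. For each time $s$ of age at least $1$, put $s'=\min(s-L_0/\lambda_i,\,T)$. The *element* $v_{i,l,s}$ is the frozen one-form with
$$v_{i,l,s}(s')=-\psi_l\big(P_i(s,s')x_h/z\big)\,\nabla\zeta_i^E(s').$$
For large $L_0$ this is supported in $|x_h|\le z/4$. Finally, set
$$v_i^E=\sum_{l=1}^2\int_{t_i}^{T+1/\mu_i}\bar m_i(s)\,(\mathsf C_i)_{ll}(s)\,v_{i,l,s}\,ds,\qquad q_i=\operatorname{curl}(v_i^F+v_i^E),\qquad q=\sum_{i\ge0}q_i .$$

We record the form of these potentials at earlier times.

**(P)** *Let $v$ be $v_n^F$ or an element $v_{n,l,s}$, and let $0\le m\le n$. At time $t_m$, the upper half of $v$ is supported inside $Q$ and has the form $\Psi\nabla\zeta$. Here $\zeta$ is the step of index $m$ used to construct $\zeta_n^F$ or $\zeta_n^E$, and $\sup|\Psi|$ does not increase as $m$ decreases.*

For $m=n$ this follows from the definitions and Lemma 4. On each branch, the differential of the step of index $m+1$ is $\pm1$ or $1/d$ times the transported differential of the step of index $m$. Different branches have disjoint images under the diffeomorphism $G_m$. This gives the induction step.

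## 7. Estimates for the flux

### 7.1 Used flux becomes ineffective

**Lemma 5.** *Let $t'\ge t_i$ and $1\le N\le C''$. Let $\tilde q$ be a symmetric, divergence-free, frozen field. Suppose that at time $t'$, in the length unit $\rho=z_i(t')$,*
$$\operatorname{supp}\tilde q\subset\{|z|\le|x_h|,\ N^{-1}\le|x|\le N\},\qquad\int_{B_r}|\tilde q|\le Nr^{2+\beta}.$$
*Suppose also that $\int_{t'}^T\mathsf e(t,\rho/2N)\,dt\le\epsilon_0$. Let $S_*(t)=S_j(t)$, where $j$ is the label of a fixed particle of the support, and put $\Lambda=\int_{t'}^tS_*$.*

*Then the support stays in $|x|\ge\rho/2N$, and $c'\lambda_i\le S_*\le C'\lambda_i$. In the length unit $\rho e^{-\Lambda}$, $\tilde q(t)$ has a potential that satisfies the hypothesis of Lemma 1 with exponent $\beta$, constant $C_Ne^{-\beta\Lambda}$ and radius $C_Ne^{2\Lambda}$. The constant $C_N$ depends only on $N$.*

*Proof.* We use an elementary fact. Suppose
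$$\xi'=(SM+E)\xi,\qquad S\ge0,\qquad|E|\le\epsilon'S+\mathsf e,$$
where $\epsilon'$ and $\int\mathsf e$ are small, and $|\xi_z|\le|\xi_h|$ initially. The ratio $\varkappa=|\xi_z|/|\xi_h|$ satisfies $\varkappa'\le-\frac32S\varkappa+(1+\varkappa)^2|E|$, so it stays below $2$. Hence
$$\big|(\log|\xi_h|)'-S/2\big|\le3|E|. \tag{12}$$

Apply this to each particle of the support, using (8). The particles stay in $|x_h|\ge\rho/2N$. By (7), their labels are at most $i+C''$. Their total strain is therefore at most $C'/\kappa$, so their labels are also at least $i-C'/\kappa$. This gives the bounds on $S_*$.

By (5) and (7), the target strains at two of these particles $x,x'$ differ by at most $C'\mu_i(1+|\log(|x|/|x'|)|)$. The time interval has length at most $1/\mu_i$. So (12) and Gronwall's inequality give $|\log(|x|/|x'|)|\le C'\epsilon/\kappa$.

Consider the smallest spherical shell containing the support and its projection onto $z=0$. On this shell we now have
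$$|\nabla w-S_*M|\le C'\epsilon S_*+\mathsf e(t,\rho/2N).$$
Any two points of the shell are joined inside it by a path of length at most twice their distance. So (12) also applies to differences of trajectories.

Work in the unit $\rho$, and let $\lesssim$ hide factors $C_Ne^{C'\epsilon\Lambda}$. Since $w_z=0$ on $z=0$, at time $t$ the support lies in $|z|\lesssim e^{-\Lambda}$, $|x_h|\lesssim e^{\Lambda/2}$. Also $|D\Phi_{t'\to t}|\lesssim e^{\Lambda/2}$ on the support.

Take a vertical cylinder of radius $r$ at time $t$, and consider its preimage in $\operatorname{supp}\tilde q(t')$. By (12) there is $r'\lesssim re^{-\Lambda/2}$ such that this preimage meets each horizontal slab of thickness $r'$ in a set of diameter at most $2r'$. Summing over the slabs,
$$\int_{\rm cylinder}|\tilde q(t)|\lesssim e^{\Lambda/2}(re^{-\Lambda/2})^{1+\beta}=r^{1+\beta}e^{-\beta\Lambda/2}.$$

Put $v=\int_z^\infty(-\tilde q_2,\tilde q_1,0)\,dz'$, so that $\operatorname{curl}v=\tilde q$. Since $\tilde q_h$ is odd in $z$, $v$ is also supported in $|z|\lesssim e^{-\Lambda}$. Hence
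$$\int_{B_r}|v|\lesssim\min(r,e^{-\Lambda})\,r^{1+\beta}e^{-\beta\Lambda/2}.$$
In the unit $\rho e^{-\Lambda}$ the right side becomes $\min(r,1)\,r^{1+\beta}e^{-3\beta\Lambda/2}$. The claim follows for small $\epsilon$. ∎

The lemma applies to all our pieces.

- **The field $\operatorname{curl}v_n^F$.** At the end of the $n$-th pause its support is close to that of $\bar q(1)$, so it avoids the $z$-axis. After a bounded strain in the pulse it lies in $|z|\le|x_h|$. The lemma then applies with $N\le C$, since the integral of $\mathsf e$ is at most $C((1+H)\delta+e^{-\beta\tau/4}+\kappa)$.

- **The field $\operatorname{curl}v_{i,l,s}$.** Over times $O(1/\lambda_i)$ around $s$, the flow is $o(1)$-close to the linear flow of $A_i$, in $C^1$ on compact subsets of $\mathbb R^3\setminus0$ in the unit $z_i$. This follows from (9) and (11). Since $\psi_l$ is constant near $0$, the lemma applies at $t'=s+L_0/\lambda_i$, with $N\le C''$, if $L_0$ is large.

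### 7.2 Stored flux is square integrable

Since $z_j\le Z\ell_j$, (8) gives for each fixed $N$
$$|\nabla w|+|w|/|x|\le C_{\kappa,N}\lambda_n+2C_*1_{t\ge t_*}\qquad(t\ge t_n,\ |x|\ge\ell_n/N). \tag{13}$$
The integral of the right side over $[t_n,T)$ is bounded independently of $n$.

**Lemma 6.** *The field $q(0)$ is compactly supported and lies in $L^p$ for some $p>2$. Moreover,*
$$\sup_{t<T}\|q_n(t)\|_{L^1\cap L^{4/3}}\le C_\kappa\ell_0^{1/4}2^{-n}.$$

*Proof.* At time $t_n$, each of $v_n^F$ and $v_n^E$ has the form $\Psi\nabla\zeta$ with $|\nabla\Psi|\le C_\kappa\lambda_n/\ell_n$ in physical variables. For $v_n^E$ this uses (13) on $\mathcal D_n$. By (10),
$$\|q_n(t_n)\|_\infty\le C_\kappa\lambda_n\ell_n^{-2}(2\Gamma/d)^n,\qquad\|q_n(t_n)\|_1\le C_\kappa\lambda_n\ell_n .$$

By (P), at each time $t_m$ with $m\le n-k_1$, the field $q_n$ is orthogonal to $\nabla\zeta_m$ and vanishes where $\nabla\zeta_m$ does. So it is horizontal up to a relative error $e^{-\tau}$, and it is supported over $\bigcup I_j$.

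By Lemma 2(b), one forward period acts on the horizontal part of such a vector by $e^{\tau/2}\operatorname{diag}(\rho g'/b,1/\rho)$, up to an arbitrarily small relative error. Consecutive frames differ by $\mathcal R$, which exchanges the two horizontal directions. So **two periods multiply the length of every such vector by at least $e^\tau\Gamma/8$.**

The flow preserves volume, and $\ell_m/\ell_{m+1}\le2e^\tau$. For $0\le m\le n$ we conclude that
$$\|q_n(t_m)\|_2^2\le C_\kappa\Big(\frac8{e^\tau\Gamma}\Big)^{n-m}\frac{\lambda_n^2}{\ell_n}\Big(\frac{2\Gamma}d\Big)^n\le C_\kappa\frac{\lambda_m^2\Gamma^m}{\ell_m}\Big(\frac{32e^{2\kappa}}d\Big)^{n-m}. \tag{14}$$
The last ratio is below $\frac14$, because $d=200$. So $\|q_n(0)\|_2$ decays geometrically, while $\|q_n(0)\|_\infty$ grows at most geometrically. Interpolation gives summability in $L^p$ for some $p>2$.

At time $t_m$ the support of $q_n$ lies in $|x|\le C\ell_m$. By (14) and Hölder's inequality, for large $\tau$,
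$$\|q_n(t_m)\|_{L^1\cap L^{4/3}}\le C_\kappa\lambda_m\Gamma^{m/2}\ell_m^{1/4}2^{m-n}\le C_\kappa\ell_0^{1/4}2^{-n}.$$
Within one period these norms change by a bounded factor. After $t_n$, the support stays in $|x|\ge\ell_n/C_\kappa$ by Lemmas 4 and 5, and (13) applies. ∎

## 8. The fixed point

For $t\ge t_*$, let $q^{\rm v}$ solve the linear equation
$$\partial_tq^{\rm v}+[w,q^{\rm v}]=\tilde\nu(1-\Delta)^{-1}(q+q^{\rm v}),\qquad q^{\rm v}(t_*)=0 .$$
We define a new family $(V_n^+,W_i^+,Y^+)$. During the $n$-th period:

- For $i\le n$, $W_i^+$ is $(\mathcal Sv_i^E)^\circ$ in the length unit $z_i(t)$. We add $(\mathcal Sv_i^F)^\circ$ to it if $n-i>\kappa^{-1/2}$.
- $V_n^+$ is the sum of $(\mathcal Sv)^\circ$ over all the remaining potentials, in units $(\ell_n,\lambda(t))$ and rotated coordinates.
- $Y^+=\big(\mathcal K(q+q^{\rm v})-\mathcal K_0q\big)^\circ-S_0Mx$.

We show that this family belongs to $\mathcal X$.

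### 8.1 The bound (W)

Work in the length unit $z_i(t)$, and put $\Delta=\lambda_i|t-s|$.

**Future elements.** For $t\le s'$, the element $v=v_{i,l,s}(t)$ is a bounded multiple of $\nabla\zeta_i^E$. By Lemma 4, $\int_{B_r}|v|\le C''r^{2+\beta}$.

Going backward through a strain $\Lambda=\int S_i$, the physical size of $v$ grows by at most $C''e^{(1/2+C'\epsilon)\Lambda}$. Volume is preserved, and $z_i^2$ grows by at least $e^{(2-C'\epsilon)\Lambda}$. So the rescaled mass $\int|v|$ decays exponentially. If $s'=T$, the factor $P_i(s,T)$ makes the mass at time $T$ exponentially small in $\lambda_i(s-T)$. In all cases,
$$\int_{B_r}|v|\le C''\min(r^{2+\beta},e^{-c'\Delta}).$$
Lemma 1 therefore applies with exponent $\beta/2$, bounded radius, and a constant exponentially small in $\Delta$.

**Past elements.** Lemma 5 applies with $c'\Delta\le\Lambda\le C'\Delta$ for large $\Delta$. Its length unit differs from $z_i(t)$ by a factor at most $e^{C'\Delta}$.

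We can thus fix a small $\gamma\le\min(\gamma_0,\beta/4)$, independent of $B$, such that for all large $\Delta$
$$\|\mathcal Sv_{i,l,s}(t)\|_{(\gamma)}\le C''e^{-c'\Delta}.$$
Fix $L$, after $B$ and before $\kappa$, so large that Lemma 3 applies and the elements with $\Delta>L$ contribute at most $\epsilon\mu_i/4$ in this seminorm. By the same argument, the added term $\mathcal Sv_i^F$ contributes at most $C\lambda_ie^{-c'\kappa^{-1/2}}=o(\mu_i)$.

**Current elements.** Suppose $\Delta\le L$. The relevant ages exceed $\frac12$, so the flow between $s'$ and $t$ is $o(1)$-close in $C^1$ to the linear flow of $A_i$. By Lemma 4, $\zeta_i^E(t,x)=\zeta(z)+o(1)$ uniformly, where $\zeta(z)=\zeta_i^E(t,0,z)$. Hence
$$v_{i,l,s}(t)+\psi_l\big(P_i(s,t)x_h/z\big)\nabla\zeta(z)$$
tends to $0$ in distributions as $\kappa\to0$, uniformly in all the data. Both terms have uniformly bounded supports and satisfy $\int_{B_r}|\cdot|\le C''r^{2+\beta}$. By Lemma 1 and the Arzelà–Ascoli theorem, the velocity generated by their sum is $o(1)$ in $\|\cdot\|_{(\gamma)}$.

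Decompose $\nabla\zeta$ into flat sheets. Up to an error at most $\epsilon\mu_i/2$ in $\|\cdot\|_{(\gamma)}$, we obtain
$$\nabla W_i^+(t,x)=\mu_i\int\nabla u_L(x/z')\,d\zeta(z'),$$
where $d\zeta$ is a probability measure on $|\log z'|\le D_i$. Lemma 3 and $K\ge2K_0+1$ now give both inequalities in (W).

### 8.2 The bound (V)

We first treat the $n$-th pause.

**Earlier folding potentials.** Consider $v_{n-j}^F$ with $1\le j\le\kappa^{-1/2}$. The labels in Lemma 5 lie within $C'\kappa^{-1/2}$ of $n$. So $S_*=\tau\lambda\mathsf p$ and $|\Lambda-\tau j|\le C$. The potential given by that lemma is supported in $|x|\le Ce^{3\tau j}$ in the unit $\ell_n$. Its contribution to $\nabla V_n^+$ is therefore at most $Ce^{-\beta\tau j/4}\langle x\rangle^{-\beta/4}$.

**Later potentials.** One backward period multiplies the rescaled mass of a potential by at most $\sup\|DG^{-1}\|\,|\det DG|\le Ce^{-3\tau/2}$. By (P) and (10), the potential $v=v_{n+j}^F$ satisfies
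$$\int_{B_r}|v|\le Ce^{\kappa j}\min(r^{2+\beta},e^{-\tau j})$$
throughout the pause, and it has bounded support. Its contribution is at most $Ce^{-c\tau j}\langle x\rangle^{-2}$.

The elements of $v_{n+j}^E$ obey the same estimate with $C''$ in place of $C$. They also have the exponentially small mass found in Section 8.1, and they carry the weight $\bar m_{n+j}=O(\kappa\lambda_{n+j})$. Together they contribute $o(1)\langle x\rangle^{-2}$.

For large $\tau$, all the terms so far sum to at most $h_0\langle x\rangle^{-\beta/4}$.

**The current folding potential.** Up to time $\vartheta$, on a fixed ball, the integrated difference between the rescaled $\nabla w$ and $\nabla U$ is at most $h=h(\vartheta)$. Since $\nabla U$ is log-Lipschitz, the two flows differ by at most $\bar Ch$, and their derivatives by at most $\bar C\varpi(h)$.

On each vertical line, $\partial_z\zeta_n^F\,dz$ is a probability measure supported within $h_0$ of $z_*$. Also $|\nabla_h\zeta_n^F|\le h_0\,\partial_z\zeta_n^F$. We can therefore parametrize both $\operatorname{curl}v_n^F$ and $\bar q$ by the measure $\partial_z\zeta_n^F\,dx$ over $\operatorname{supp}\nabla\psi_0$. Corresponding positions differ by at most $\bar Ch$, and corresponding vectors by at most $\bar C\varpi(h)$. Both image measures give mass at most $\bar Cr^2$ to balls of radius $r$.

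The kernel of $\nabla\mathcal K_0$ is homogeneous of degree $-1$. Splitting the integral at distance $\bar Ch$ from $x$ gives
$$|\nabla\mathcal Sv_n^F-\nabla U|\le\bar C\varpi(h)\langle x\rangle^{-1}.$$
The factor $\lambda_n/\lambda(t)=1+O(\kappa)$ is absorbed in this bound. Taking $\bar C_0=\bar C+1$ proves (V) in the pause.

**The pulse.** By (8) and $\int\eta\le1$, the flow during the pulse is globally bi-Lipschitz with constant at most $e^{3\tau}$. Transport the potentials used above from the end of the pause, and apply Lemma 1. For $v_n^F$ use (10). This gives (V) with a constant that depends only on the parameters up to $\tau$. We take $H$ to be this constant.

### 8.3 The bound (Y)

We claim that on any trajectory ending at $x$ at time $t$,
$$|D\Phi_{s\to t}|\le C_\kappa(1+|x|^{-1.1})\qquad(s\le t). \tag{15}$$
By (13) there is $C_2=C_\kappa$ with the following property. If $|x|\ge C_2\ell_n$ and $t\ge t_n$, then the trajectory stays in $|x|\ge\ell_n$ on $[t_n,t]$, and the stretching on that interval is bounded. Take the least $n$ with $|x|\ge C_2\ell_n$.

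We have $S_j\le\tau\lambda(\mathsf p+1)$, and the largest eigenvalue of $M$ is $\frac12$. By (8), each period before $t_n$ therefore stretches by at most $e^{\tau+C}\le e^{1.1\tau}$. If $n\ge1$, then $|x|\le C_2e^{-\tau(n-1)}$. This proves (15).

The function $|x|^{-1.1}$ is locally in $L^{8/3}$, and $(1-\Delta)^{-1}$ maps both $L^{4/3}$ and $L^2$ into $L^2\cap L^8$. Duhamel's formula, (15) and Lemma 6 give
$$\|q^{\rm v}(t)\|_2\le C_\kappa\nu\int_{t_*}^t\big(1+\|q^{\rm v}(s)\|_2\big)\,ds .$$
So $q^{\rm v}$ is bounded in $L^2$ up to $T$, and $\nabla\mathcal Kq^{\rm v}$ is bounded in $H^2\subset C^{1/2}$. Together with (3) and Lemma 6, this bounds $\nabla Y^+$ in $C^{1/2}$.

All our estimates have used $C_*$ only through $C_*(T-t_*)\le\kappa$. We may therefore take $C_*$ to be the bound just obtained, and then choose $t_*$.

### 8.4 Proof of the theorem

The applications of Lemma 1 above also bound each new gradient in $C^{\beta/2}$, independently of the Hölder constants in the definition of $\mathcal X$. Fix those constants accordingly. We now have a map $\mathcal X\to\mathcal X$.

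Give $\mathcal X$ the product of the weak-$*$ topologies of the gradients in $L^\infty$. Then it is convex, compact and metrizable.

The map is continuous. Along a convergent sequence, equicontinuity in $x$ makes the time integrals of the gradients converge locally uniformly. By induction on the period, so do $z_i$, $P_i$, the flows with their first derivatives, the numbers $b_n$, and the steps. On $\mathcal D_i$ this convergence extends to $t=T$, by (13). The coefficients $(\mathsf C_i)_{ll}$ converge weak-$*$ and are integrated against uniformly convergent elements. So each potential converges, and Lemma 6 and Section 8.2 control the tails of the sums. Then $(1-\Delta)^{-1}q$ converges in $L^2$, and so does $q^{\rm v}$, by Duhamel's formula on compact time intervals. Hence the new families converge.

By the Schauder–Tychonoff theorem there is a fixed point. For $t\ge t_*$, (6) then reads
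$$w=S_0Mx+(\mathcal K_0q)^\circ+Y=\big(\mathcal K(q+q^{\rm v})\big)^\circ .$$
Thus $q+q^{\rm v}$ solves (2) on $[t_*,T)$.

The velocity is Lipschitz on each period. By Lemma 6 and the linear equation for $q^{\rm v}$,
$$q+q^{\rm v}\in C([t_*,T);L^2\cap L^{6/5}).$$
It follows that $\mathcal K(q+q^{\rm v})\in C([t_*,T);H^3)$. Undoing the changes of variables of Section 2 gives a solution $u$ of (1).

Its initial field $q(t_*)$ is compactly supported and lies in $L^p$ for some $p>2$. Moreover,
$$\|u(0)\|_{H^1}\le C\|q(t_*)\|_{L^{6/5}}\le C_\kappa\ell_0^{1/4}.$$
This norm and the lifespan are as small as we wish, by the choice of $\ell_0$ and $t_*$.

Finally, (8) at the origin gives
$$\int_{t_n}^{t_{n+1}}|\nabla w(t,0)|\,dt\ge\tau-C\ge1$$
for every $n$. Infinitely many periods lie in $[t_*,T)$, so $\int_0^{T^*}\|\nabla u\|_{L^\infty}dt=\infty$. ∎
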